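# Almost sure well-posedness of supercritical Schrödinger equations with Wiener-randomized $L^2$ data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear Schrödinger equation on $\mathbb R^d$ with a mass-supercritical homogeneous polynomial nonlinearity of degree $p\ge3$. We prove that it is almost surely locally well-posed for the unit-scale Wiener randomization of any $L^2$ function, in every dimension and for every such $p$. Small $L^2$ data scatter with high probability. Earlier results went at most one derivative below the scaling exponent. The exponent $s=0$ is optimal for the solution class considered.

## 1. Introduction

Consider
$$(i\partial_t+\Delta)u=F(u),\qquad u(0)=\phi,\qquad x\in\mathbb R^d. \tag{1.1}$$
Here $F(u)=P(u,\bar u)$, where $P$ is a homogeneous polynomial with complex coefficients, of degree
$$p\ge3,\qquad p>1+4/d. \tag{1.2}$$
The main example is $\pm|u|^{p-1}u$ with $p$ odd. The scaling exponent is $s_c=\frac d2-\frac2{p-1}>0$, and the main example is ill-posed in $H^s$ for $s<s_c$ [CCT].

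Fix a bounded, compactly supported $\psi$ with $\sum_{k\in\mathbb Z^d}\psi(\cdot-k)=1$. Let $g_k$ be independent, mean-zero complex random variables with $\mu_\ell:=\sup_k\|g_k\|_{L^\ell}<\infty$ for every $\ell<\infty$. The *Wiener randomization* of $f$ [BOP1, LM] is
$$f^\omega=\sum_k g_kf_k,\qquad \widehat{f_k}=\psi(\cdot-k)\widehat f .$$
It does not improve Sobolev regularity. The problem is to find the lowest $s$ such that (1.1) with datum $f^\omega$ is almost surely well-posed for every $f\in H^s$.

### Previous results

- For the cubic equation in $d\ge3$, Bényi, Oh and Pocovnicu [BOP1] obtained $s>\frac{d-1}{d+1}s_c$. This was lowered to $s>\frac16$ for $d=3$ in [BOP2], and to $s>\frac13$ for $d=4$ by Dodson, Lührmann and Mendelson [DLM].
- The best cubic result in Sobolev spaces is due to Casteras, Földes and Uraltsev [CFU]; see also [CFOU]. They prove local well-posedness and small data scattering for $s>0$ if $d=3$, for $s>\frac14$ if $d=4$, and for $s>\frac{d-4}2=s_c-1$ if $d\ge5$.
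- For the quintic equation in $d\geq 3$, Brereton [Bre] obtained $s>s_c-\frac12$.
- Pocovnicu and Wang [PW] use the dispersive estimate and Lebesgue spaces with exponent above 2. This method reaches $L^2$ data, locally in time, when $s_c<1$.

These works place a remainder in a deterministically critical or subcritical space. To my knowledge, no earlier result reaches $s\le s_c-1$, so the required regularity grows like $d/2$. The results of Spitz [Sp] and Shen, Soffer and Wu [SSW] use stronger randomizations. The random tensor theory of Deng, Nahmod and Yue [DNY] concerns particular Gaussian data on the torus.

### New results

Let $r=(p-1)(d+2)/2$. For an interval $I\ni0$, bounded or not, set
$$\mathcal S=\mathcal S(I)=(L^p_tL^{2p}_x\cap L^r_{t,x})(I\times\mathbb R^d),\qquad \tau=\min(1,|I|)^{1/(2r)},$$
$$\mathcal DG(t)=-i\int_0^te^{i(t-t')\Delta}G(t')\,dt'.$$
A *solution on $I$* is a function $u\in\mathcal S(I)$ with $u=e^{it\Delta}\phi+\mathcal DF(u)$. Since $F(u)\in L^1_tL^2_x$, a solution with $\phi\in L^2$ lies in $C(I;L^2)$.

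**Theorem 1.** *Let $d\ge1$ and assume (1.2). Let $f\in L^2(\mathbb R^d)$ and $\eta=\tau\|f\|_{L^2}$. Outside an event whose probability is at most $C_R\eta^R$ for every $R>0$, equation (1.1) with datum $f^\omega$ has a unique solution on $I$. If $\mu_\ell\lesssim\sqrt\ell$, as for Gaussians or random signs, this probability is at most $C\exp(-\eta^{-c})$. The constants do not depend on $f$ or $I$. In particular:*

1. *For every $f\in L^2$, almost surely there is a unique solution on $[-T,T]$ for some $T=T(\omega)>0$.*
2. *With probability at least $1-C_R\|f\|_{L^2}^R$, the solution is global and scatters in $L^2$.*

*If $f\in H^s$ with $s\ge0$, these solutions are almost surely continuous in $H^s$, and the global ones scatter in $H^s$.*

The solutions constructed depend Lipschitz continuously on their data in $L^2$ (Lemma 3). The local statement is new for all energy-critical and energy-supercritical equations in (1.2), that is, for $d=3$, $p\ge5$ and for $d\ge4$, $p\ge3$. The theorem also gives the endpoint $s=0$ of the three-dimensional scattering theorem of [CFU].

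**Proposition 2.** *Let the $g_k$ be identically distributed and not almost surely zero. There is $f\in\bigcap_{s<0}H^s$ such that, almost surely, (1.1) with datum $f^\omega$ has no solution on any interval $[0,T]$.*

Thus $s=0$ is the exact threshold for this solution class. We make no claim about weaker or renormalized solutions below $L^2$, or about global existence for large data.

### Method

We start from the scheme that Collot and Germain [CG] used to study the kinetic wave equation. They truncate the tree expansion of the solution at high order and bound its terms on average. They then invert the linearized operator around the truncation and remove the very small residual by contraction.

We iterate this scheme infinitely often, as in a Nash–Moser argument. Each step expands around the solution produced by the previous step. The terms of the new expansion are controlled by Cauchy's estimate, because the induction keeps the solution holomorphic in all the modes not yet added. No remainder has to lie in $H^{s_c}$.

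Conditioning on earlier scales is familiar from Bringmann [Bri] and [DNY]. Here the modes are ordered by amplitude rather than frequency. To reach $s=0$, we bundle modes with well-separated velocities and measure them in a Morrey-type norm, of the kind used in refined Strichartz inequalities [Bo].

Section 3 proves an abstract existence theorem. Sections 4 and 5 apply it to (1.1). All implicit constants are independent of $I$ and $f$.

## 2. Deterministic facts

Let $q=2(d+2)/d$, and define $\tilde p$ by $2/p+d/\tilde p=d/2$. By (1.2), $2<\tilde p<2p$ and $r\ge p$. Set $H=L^\infty_tL^2_x\cap L^q_{t,x}\cap L^p_tL^{\tilde p}_x$. The Strichartz estimates [T, §2.3] give
$$\|e^{it\Delta}\phi\|_H\lesssim\|\phi\|_{L^2},\qquad \|\mathcal DG\|_H\lesssim\min\big(\|G\|_{L^1L^2},\|G\|_{L^{q'}_{t,x}}\big). \tag{2.1}$$
Hölder's inequality gives
$$\|u_1\cdots u_p\|_{L^1L^2}\le\prod_l\|u_l\|_{\mathcal S},\qquad \|u_1\cdots u_p\|_{L^{q'}}\le\|u_1\|_{L^q}\prod_{l\ge2}\|u_l\|_{L^r}. \tag{2.2}$$
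Let $\varepsilon_0>0$ be small, depending on $d$ and $F$. Let $\mathcal G\subset L^2$ be the set of data that have a solution on $I$ with $\|u\|_{\mathcal S}\le\varepsilon_0$.

**Lemma 3.**

1. *A datum in $L^2$ has at most one solution on $I$.*
2. *The set $\mathcal G$ is closed in $L^2$, and $\phi\mapsto u$ is Lipschitz from $\mathcal G$ to $H$.*
3. *A solution with datum in $H^s$, $s\ge0$, lies in $C(I;H^s)$. If $I=\mathbb R$, it scatters in $H^s$.*

*Proof.* By (2.1) and (2.2), solutions lie in $H$, and any two satisfy
$$\|u-u'\|_H\le C\|u(0)-u'(0)\|_{L^2}+C(\|u\|_{L^r}+\|u'\|_{L^r})^{p-1}\|u-u'\|_H .$$
This gives the Lipschitz bound. It also gives uniqueness, after splitting $I$ into finitely many intervals on which the $L^r$ norms are small.

Suppose $\phi_j\in\mathcal G$ and $\phi_j\to\phi$ in $L^2$. The solutions $u_j$ converge in $H$ to some $u$, and $\|u\|_{\mathcal S}\le\varepsilon_0$ by Fatou's lemma. By (2.2), $F(u_j)\to F(u)$ in $L^{q'}$. Hence $\phi\in\mathcal G$.

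Part 3 for $s=0$ follows from $F(u)\in L^1L^2$. Let $s>0$, and use smooth Littlewood–Paley projections. For a large dyadic $D=D(p)$ we have $P_{>N}F(P_{\le N/D}u)=0$. So on an interval $J\ni t_0$, the quantity $\alpha(N)=\|P_{>N}u\|_{H(J)}$ obeys
$$\alpha(N)\le C\|P_{>N}u(t_0)\|_{L^2}+C\|u\|_{L^r(J)}^{p-1}\alpha(N/D).$$
Split $I$ into finitely many $J$ with $CD^s\|u\|_{L^r(J)}^{p-1}\le\frac12$. Multiply by $N^s$, take the $\ell^2$ norm over dyadic $1\le N\le N'$, absorb the last term, and let $N'\to\infty$. Treating the intervals in turn, we get
$$\sum_{N\ge1}N^{2s}\sup_{t\in I}\|P_{>N}u(t)\|_{L^2}^2<\infty.$$
This upgrades continuity and scattering from $L^2$ to $H^s$. ∎

## 3. An abstract existence theorem

Let $Y\subset S$ be complex Banach spaces with $\|\cdot\|_S\le\|\cdot\|_Y$. Let $B:Y^p\to Y$ be symmetric and $p$-linear. Write
$$B(u)=B(u,\dots,u),\qquad L_W=\mathrm{Id}-pB(W,\dots,W,\cdot).$$
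Assume that there are $C_0\ge1$ and $0<\theta<1$ with the following properties.

**(A1)** For $\ell\ge2$, finite sequences of $S$-valued martingale differences satisfy
$$\Big\|\sum d_i\Big\|_{L^\ell(\Omega;S)}\le C_0\ell\Big(\sum\|d_i\|^2_{L^\ell(\Omega;S)}\Big)^{1/2}.$$

**(A2)** $\|B(u_1,\dots,u_p)\|_Y\le\prod_l\|u_l\|_Y^{1-\theta}\|u_l\|_S^\theta$.

**(A3)** If $\|W\|_S\le1$ and $\|W\|_Y\le K$ with $K\ge2$, then $L_W$ is invertible on $Y$ and $\|L_W^{-1}\|\le K^{C_0}$.

A contraction argument solves $u=z+B(u)$ when $z$ is a small $\ell^1$ sum in $Y$. The next theorem allows random sums that are only slightly better than $\ell^2$.

**Theorem 4.** *Let $\gamma>0$. There are integers $N_*,A_*$, depending only on $p,C_0,\theta,\gamma$, with the following property. Let $N_0\ge N_*$ be an integer and let $n_0=N_0^{A_*}$. Suppose that $z_0,v_{i,\nu}\in Y$, for $i>n_0$ and $1\le\nu\le i^4$, satisfy*
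$$\|z_0\|_Y\le\tfrac18,\qquad \|v_{i,\nu}\|_Y\le\tfrac18\, i^{-1/2-2\gamma}. \tag{3.1}$$
*Let $J_i$ be independent and uniform on $\{1,\dots,i^4\}$. Then there are deterministic integers $n_j\uparrow\infty$ such that, with probability at least $1-e^{-N_0}$, for every $j$ the equation*
$$u=z_j+B(u),\qquad z_j=z_0+\sum_{n_0<i\le n_j}\Big(v_{i,J_i}-i^{-4}\sum_\nu v_{i,\nu}\Big),$$
*has a solution $u\in Y$ with $\|u\|_S\le1$.*

We need a moment bound. Inside a multilinear map, $h^m$ means that $h$ is repeated $m$ times.

**Lemma 5.** *Let $h_1,\dots,h_n$ be independent, mean-zero, finitely valued random vectors in a Banach space $E$, with $\|h_i\|\le b_i$ and $\sum b_i^2\le b^2$. Let $h=\sum h_i$, $M\ge2$ and $a=2C_0M^2b$. For $0\le m\le M$, every bounded symmetric $m$-linear map $T:E^m\to S$ satisfies*
$$\|T(h^m)\|_{L^M(\Omega;S)}\le\|T\|a^m.$$

*Proof.* We induct on $m$, for all $T$ and $n$ at once. The case $m=0$ is trivial. Normalize $\|T\|=1$ and put $s_i=h_1+\dots+h_i$. Then
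$$T(h^m)=\sum_i\sum_{k=1}^m\binom mk T(h_i^k,s_{i-1}^{m-k}).$$
Conditioning on $h_i$ and using the induction hypothesis gives $\|T(h_i^k,s_{i-1}^{m-k})\|_{L^M(\Omega;S)}\le b_i^ka^{m-k}$.

The terms with $k=1$ are martingale differences, so (A1) applies to them. For $k\ge2$ we use $\sum b_i^k\le b^k$. The total is at most
$$C_0M^2b\,a^{m-1}+\sum_{k\ge2}(Mb)^ka^{m-k}\le a^m\Big(\frac12+\sum_{k\ge2}2^{-k}\Big)=a^m.\qquad∎$$

### Proof of Theorem 4

**Parameters.** Choose $\beta\in(0,1)$ with $(1-\theta)p^{1-\beta}\le1-\theta/2$. Choose integers $\Lambda\ge\max(4,2/(1-\beta))$ and $A\ge4/\gamma$. Put $A_*=A\Lambda$ and
$$N_{j+1}=N_j^\Lambda,\qquad n_j=N_{j+1}^A,\qquad w_j(i)=i^{-1/2-\gamma-\gamma2^{-j}}.$$
The numerical inequalities below hold for all $j$ once $N_*$ is large.

Let $E_j$ be the space of complex sequences $\zeta=(\zeta_\alpha)$, indexed by $\alpha=(i,\nu)$ with $i>n_j$, with norm $|\zeta|_j=\sum_\alpha|\zeta_\alpha|w_j(i)$. Denote its coordinate vectors by $e_\alpha$. Extension by zero embeds $E_{j+1}$ contractively in $E_j$. Set $Z\zeta=\sum\zeta_\alpha v_\alpha$, so that $\|Z\zeta\|_Y\le|\zeta|_j/8$.

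**Induction hypothesis $(H_j)$.** There is a holomorphic map $U_j$ from the open unit ball of $E_j$ to $Y$, depending only on $(J_i)_{i\le n_j}$, such that
$$U_j(\zeta)=z_j+Z\zeta+B(U_j(\zeta)),\qquad \|U_j(\zeta)\|_S\le1-2^{-j-1},\qquad\|U_j(\zeta)\|_Y\le e^{N_j}. \tag{3.2}$$

By (A2), $B$ has norm at most 1 on $Y$. Contraction in the ball of radius $\frac12$ therefore gives $(H_0)$.

Now fix values of $(J_i)_{i\le n_j}$ for which $(H_j)$ holds. Write
$$N=N_j,\qquad M=N_{j+1},\qquad\delta=2^{-j-4}.$$
We show that $(H_{j+1})$ holds with conditional probability at least $1-e^{-M/2}$. This proves the theorem, because $\sum_je^{-N_{j+1}/2}\le e^{-N_0}$ and we can take $u=U_j(0)$.

**Step 1: the expansion is small in $S$.** Write the Taylor series of $U_j$ at $0$ as $\sum_mT_m(\zeta^m)$, where $T_m:E_j^m\to Y$ is bounded and symmetric. Cauchy's estimate and polarization give
$$\|T_m\|_{E_j^m\to S}\le m^m/m!\le e^m.$$
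Let
$$h=\sum_{n_j<i\le n_{j+1}}h_i,\qquad h_i=e_{(i,J_i)}-i^{-4}\sum_\nu e_{(i,\nu)}.$$
Then $z_{j+1}=z_j+Zh$. For $|\zeta|_{j+1}<1$ and $0\le m\le M$, define
$$W_m=T_m((h+\zeta)^m).$$
The vector $h$ may lie far outside the unit ball, but we use only finitely many terms of the series.

We have $|h_i|_j\le2i^{-1/2-\gamma}$, and the $\ell^2$ norm of these bounds is $O(n_j^{-\gamma})=O(M^{-4})$. So Lemma 5 applies with $a\le1/M$. Take $1\le m\le M$, $0\le k\le m$, and indices $\alpha_l=(i_l,\nu_l)$ with $i_l>n_{j+1}$. By Lemma 5 and Markov's inequality, the bound
$$\|T_m(e_{\alpha_1},\dots,e_{\alpha_k},h^{m-k})\|_S\le2e^mM^{-(m-k)}\prod_{l=1}^kw_j(i_l)\,i_l^{6/M} \tag{3.3}$$
fails with probability at most $2^{-M}\prod_li_l^{-6}$. Since $\sum_{i\ge2}i^4i^{-6}\le1$, all the bounds (3.3) hold together outside an event of probability at most $(M+1)^22^{-M}\le e^{-M/2}$. We assume them from now on.

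We have $6/M\le\gamma2^{-j-2}$. Hence, for $|\zeta|_{j+1}<1$,
$$\sum_\alpha|\zeta_\alpha|w_j(i)i^{6/M}\le\sup_{i>n_{j+1}}i^{6/M-\gamma2^{-j-1}}\le n_{j+1}^{-\gamma2^{-j-2}}\le N_0^{-2^j}.$$
Expanding $W_m$ by multilinearity gives, for all such $\zeta$ simultaneously,
$$\|W_m\|_S\le2e^m\big(M^{-1}+N_0^{-2^j}\big)^m\le\delta^m\qquad(1\le m\le M). \tag{3.4}$$

**Step 2: the loss in $Y$ is subexponential in $m$.** Comparing homogeneous terms in (3.2) gives polynomial identities, which hold on all of $E_j$:
$$W_0=z_j+B(W_0),\qquad L_{W_0}W_1=Z(h+\zeta),$$
$$L_{W_0}W_m=\sum_{\substack{m_1+\dots+m_p=m\\0\le m_l<m}}B(W_{m_1},\dots,W_{m_p})\qquad(m\ge2). \tag{3.5}$$
Put $x_m=\delta^{-m}\|W_m\|_Y$, so that $x_0\le e^N$. By (A2), (3.4) and $\|W_0\|_S\le1$,
$$\|B(W_{m_1},\dots,W_{m_p})\|_Y\le\delta^{m_1+\dots+m_p}\prod_lx_{m_l}^{1-\theta}. \tag{3.6}$$
By (A3), $\|L_{W_0}^{-1}\|\le e^{C_0N}$. The quantities $|h+\zeta|_j\le2n_{j+1}+1$, $\delta^{-1}$ and $(M+1)^p$ are bounded by fixed powers of $N$. So, with $C_1=C_0+p+1$,
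$$x_1\le e^{C_1N},\qquad x_m\le e^{C_1N}\max\prod_{l:\,m_l\ge1}x_{m_l}^{1-\theta}\quad(2\le m\le M),$$
where the maximum runs over the tuples in (3.5).

We claim that $x_m\le\exp(2C_1\theta^{-1}Nm^\beta)$ for $1\le m\le M$. This holds for $m=1$. By concavity, $\sum m_l^\beta\le p^{1-\beta}m^\beta$. Induction and the choice of $\beta$ then give
$$\log x_m\le C_1N+(1-\theta/2)\,2C_1\theta^{-1}Nm^\beta\le2C_1\theta^{-1}Nm^\beta.$$
Consequently
$$\|W_m\|_Y\le K\delta^m\quad(0\le m\le M),\qquad K:=\exp(2C_1\theta^{-1}NM^\beta). \tag{3.7}$$
The choice of $\Lambda$ gives $NM^\beta\le M/N$. Thus any fixed power of $K$ is at most $e^{M/10}$ when $N_*$ is large.

**Step 3: the approximate solution.** Let $W=\sum_{m=0}^MW_m$. Then
$$\|W\|_Y\le2K,\qquad \|W\|_S\le1-2^{-j-1}+2\delta<1.$$
By the identities in Step 2, the residual is
$$\mathcal E:=z_{j+1}+Z\zeta+B(W)-W=\sum_{\substack{0\le m_l\le M\\m_1+\dots+m_p>M}}B(W_{m_1},\dots,W_{m_p}).$$
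By (3.6), (3.7) and $\delta\le1/16$,
$$\|\mathcal E\|_Y\le(M+1)^pK^p\delta^M\le e^{-M}.$$

**Step 4: the correction.** The function $W+v$ solves the equation in $(H_{j+1})$ if
$$v=L_W^{-1}\Big(\mathcal E+\sum_{k=2}^p\binom pkB(W^{p-k},v^k)\Big).$$
By (A3), $\|L_W^{-1}\|\le(2K)^{C_0}$. On the ball $\|v\|_Y\le e^{-M/2}$, the right side has Lipschitz constant at most $CK^{C_0+p}e^{-M/2}\le\frac12$. At $v=0$ its norm is at most $(2K)^{C_0}e^{-M}\le\frac12e^{-M/2}$. Hence it has a fixed point $v$ in this ball.

Both $W$ and $\mathcal E$ are continuous polynomials in $\zeta$. The Picard iterates are therefore holomorphic in $\zeta$, and they converge uniformly. So $U_{j+1}=W+v$ is holomorphic, and
$$\|U_{j+1}\|_S\le1-2^{-j-1}+3\delta\le1-2^{-j-2},\qquad\|U_{j+1}\|_Y\le2K+1\le e^M.$$
This is $(H_{j+1})$. ∎

## 4. Function spaces for the Schrödinger equation

### 4.1 Unit-scale waves

Let $\square_k$ be the sharp Fourier projection to $k+[0,1)^d$. Let $V_k$ be the Banach space of functions $u=e^{it\Delta}\phi+\mathcal DG$ with $\phi=\square_k\phi$ and $G=\square_kG$. Its norm is $\|u\|_V=\|\phi\|_{L^2}+\|G\|_{L^1L^2}$.

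**Lemma 6.** *There is $\kappa>0$ such that, for $(a,b)\in\{(p,2p),(r,r)\}$, $u\in V_k$ and $u'\in V_{k'}$,*
$$\|u\|_{L^aL^b}\lesssim\tau\|u\|_V,\qquad\|uu'\|_{L^{a/2}L^{b/2}}\lesssim\tau^2\langle k-k'\rangle^{-\kappa}\|u\|_V\|u'\|_V .$$

*Proof.* We have $|u|\le|e^{it\Delta}\phi|+\int_I|e^{i(t-t')\Delta}G(t')|\,dt'$. By Minkowski's inequality it suffices to treat free waves, and we normalize their $L^2$ norms to 1.

Let $\mathcal R$ be the open set of points $(1/a,1/b)\in(0,\frac12)^2$ with $2/a+d/b<d/2$. At each point of $\mathcal R$, the Strichartz and Bernstein inequalities give $\|u\|_{L^aL^b(\mathbb R\times\mathbb R^d)}\lesssim1$, uniformly in $k$. Hence $\|uu'\|_{L^{a/2}L^{b/2}}\lesssim1$.

For large $|k-k'|$ we also have the standard bilinear estimate (cf. [Bo])
$$\|uu'\|_{L^2_{t,x}}\lesssim|k-k'|^{-1/2}.$$
To see this, suppose $|k_1-k_1'|\sim|k-k'|$. In the Fourier integral for $uu'$, freeze $\xi_2,\dots,\xi_d$, which range over a unit cube. The injective change of variables $(\xi_1,\xi')\mapsto(\xi+\xi',|\xi|^2+|\xi'|^2)$ has Jacobian $2|\xi_1-\xi_1'|$. Apply Plancherel's theorem, and then Cauchy–Schwarz in the frozen variables.

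Each point of $\mathcal R$ is a convex combination, with positive weights, of $(\frac14,\frac14)$ and a point of $\mathcal R$. Hölder's inequality therefore gives the second estimate at each point of $\mathcal R$, without $\tau$ and with some $\kappa>0$.

By (1.2), both pairs $(a,b)$ in the statement correspond to points of $\mathcal R$, and so do the pairs $(2a,b)$. If $|I|\le1$, use the latter and Hölder's inequality in time. This gains $|I|^{1/(2a)}\le\tau$ per factor. ∎

### 4.2 A Morrey norm

Put $\sigma=\min(\kappa/p,\frac12)$ and $\theta=\sigma/(2d)\le\frac14$. Let $Q$ range over the cubes $D(y+[0,2)^d)$, where $y\in\mathbb Z^d$ and $D=D_Q\in\{1,2,4,\dots\}$. Each point lies in $2^d$ cubes of each scale. For a sequence $c$ on $\mathbb Z^d$, define
$$\|c\|_{\mathfrak m}^3=\sum_QD_Q^{-3\sigma}\|c\|_{\ell^1(Q)}^3.$$

**Lemma 7.**

1. *For $3\le m\le p$,*
$$\sum_{k_1,\dots,k_m}\langle\operatorname{diam}\{k_l\}\rangle^{-\kappa}\prod_l|c^{(l)}_{k_l}|\lesssim\prod_l\|c^{(l)}\|_{\mathfrak m}.$$
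2. *$\|c\|_{\mathfrak m}\lesssim\|c\|_{\ell^1}^{1-\theta}\|c\|_{\ell^\infty}^\theta$.*
3. *Suppose $c$ is supported on at most $D_0^\sigma$ points, at mutual sup-distance at least $D_0\ge1$. Then $\|c\|_{\mathfrak m}\lesssim\|c\|_{\ell^3}$.*

*Proof.* (1) Each tuple lies in a cube with $D_Q\sim\langle\operatorname{diam}\{k_l\}\rangle$. The sum is therefore at most $C\sum_Q\prod_lD_Q^{-\sigma}\|c^{(l)}\|_{\ell^1(Q)}$. Apply Hölder's inequality and $\ell^3\subset\ell^m$.

(2) At scale $D$,
$$\sum_{D_Q=D}\|c\|^3_{\ell^1(Q)}\lesssim\|c\|_{\ell^1}^{3-3\theta}(D^d\|c\|_{\ell^\infty})^{3\theta}.$$
Multiply by $D^{-3\sigma}$ and sum, using $d\theta<\sigma$.

(3) A cube with $D_Q\le D_0/2$ contains at most one point of the support. These scales contribute $O(\|c\|_{\ell^3}^3)$. The remaining scales contribute at most $CD_0^{-3\sigma}\|c\|_{\ell^1}^3\le CD_0^{-\sigma}\|c\|_{\ell^3}^3$. ∎

Let $\mathcal Y$ be the Banach space of sequences $u=(u_k)$, $u_k\in V_k$, with finite norm $\|u\|_{\mathcal Y}=\|(\|u_k\|_V)_k\|_{\mathfrak m}$.

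To estimate a product of unit-scale waves, we apply the bilinear bound of Lemma 6 to the two most distant frequencies, and the linear bound to the others. For both pairs in that lemma we have $a,b\ge3$. So Lemma 7(1) gives
$$\Big\|\sum_k|u_k|\Big\|_{L^aL^b}^3\le\sum_{k_1,k_2,k_3}\|u_{k_1}u_{k_2}u_{k_3}\|_{L^{a/3}L^{b/3}}\lesssim\tau^3\|u\|_{\mathcal Y}^3 .$$
Thus $\sum u_k$ converges in $\mathcal S$. The sum determines its pieces, which have disjoint Fourier supports. We identify $u$ with this sum, and obtain
$$\|u\|_{\mathcal S}\lesssim\tau\|u\|_{\mathcal Y}. \tag{4.1}$$

Next let $G$ be a product of $u_1,\dots,u_p\in\mathcal Y$, in which any of the factors may be conjugated. A product of $p$ unit-scale pieces has Fourier support in $O(1)$ unit cubes. The same argument, with $(a,b)=(p,2p)$ and $m=p$, gives
$$\sum_k\|\square_kG\|_{L^1L^2}\lesssim\prod_l\tau\|u_l\|_{\mathcal Y}.$$
By Lemma 7(2),
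$$\|\mathcal DG\|_{\mathcal Y}\lesssim\Big(\prod_l\tau\|u_l\|_{\mathcal Y}\Big)^{1-\theta}\Big(\sup_k\|\square_kG\|_{L^1L^2}\Big)^\theta. \tag{4.2}$$

### 4.3 Verification of (A1)–(A3)

To make the equation holomorphic, we treat $u$ and $\bar u$ as independent unknowns $u=(u^+,u^-)$. Define complex Banach spaces of pairs by
$$\|u\|_S=\varepsilon_0^{-1}\max_\pm\|u^\pm\|_{\mathcal S},\qquad\|u\|_Y=C_*\tau\max\big(\|u^+\|_{\mathcal Y},\|\overline{u^-}\|_{\mathcal Y}\big).$$
By (4.1), $\|\cdot\|_S\le\|\cdot\|_Y$ if the constant $C_*$ is large. Let $B$ be the symmetric $p$-linear map whose diagonal is
$$B(u)=\Big(\mathcal DP(u^+,u^-),\ \overline{\mathcal DP(\overline{u^-},\overline{u^+})}\Big).$$
Up to conjugation, each component of $B(u_1,\dots,u_p)$ is a fixed linear combination of terms $\mathcal DG$ as in (4.2). Since $\tau\le1$,
$$\|B(u_1,\dots,u_p)\|_Y\lesssim C_*^{1-p(1-\theta)}\Big(\prod_l\|u_l\|_Y\Big)^{1-\theta}\Big(\max_G\sup_k\|\square_kG\|_{L^1L^2}\Big)^\theta. \tag{4.3}$$

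**Proof of (A1).** The spaces $L^aL^b$ with $2\le a,b<\infty$ are 2-uniformly smooth [Fi]. In a separable 2-uniformly smooth space, Pinelis's inequality [Pi, Theorem 4.1] states that, for $\ell\ge2$,
$$\Big\|\sum d_i\Big\|_{L^\ell}\lesssim\ell\,\big\|\max_i\|d_i\|\big\|_{L^\ell}+\sqrt\ell\,\Big\|\Big(\sum\mathbb E_{i-1}\|d_i\|^2\Big)^{1/2}\Big\|_{L^\ell}.$$
The constant depends only on the smoothness constant of the space. By the Minkowski and Jensen inequalities, both norms on the right are at most $(\sum\|d_i\|_{L^\ell}^2)^{1/2}$. Apply this to each of the norms that make up $S$.

**Proof of (A2).** Insert (2.2) in (4.3). Since $p(1-\theta)>1$, the resulting constant is at most 1 when $C_*$ is large.

**Proof of (A3).** Let $\|W\|_S\le1$ and $\|W\|_Y\le K$. Put $\mathcal K=pB(W,\dots,W,\cdot)$. Suppose $w,y\in Y$ satisfy $w-\lambda\mathcal Kw=y$ with $0\le\lambda\le1$.

By (2.1) and (2.2), the components of $v=w-y=\lambda\mathcal Kw$ lie in $H$. Writing $v=\lambda\mathcal Ky+\lambda\mathcal Kv$, the same estimates give
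$$\|v\|_H\le C\|y\|_S+C\varepsilon_0^{p-1}\|v\|_H.$$
Hence $\|v\|_H\lesssim\|y\|_Y$.

Now apply (4.3) to $\mathcal Kw$. In each product $G$, split the factor $w$ as $y+v$.

- The part containing $y$ is $O(\|y\|_Y)$ in $L^1L^2$.
- The part containing $v$ is $O(\|v\|_{L^pL^{\tilde p}})$ in $L^1L^\rho$, where $\frac1\rho=\frac{p-1}{2p}+\frac1{\tilde p}\in(\frac12,1)$. By the Hausdorff–Young and Hölder inequalities, $\square_k:L^\rho\to L^2$ is bounded uniformly in $k$.

Therefore $\sup_k\|\square_kG\|_{L^1L^2}\lesssim\|y\|_Y$, and (4.3) gives
$$\|w\|_Y\le\|y\|_Y+CK^p\|w\|_Y^{1-\theta}\|y\|_Y^\theta.$$
By Young's inequality, $\|w\|_Y\lesssim K^{p/\theta}\|y\|_Y$, uniformly in $\lambda$. The method of continuity shows that $L_W=\mathrm{Id}-\mathcal K$ is invertible with this bound. Since $K\ge2$, (A3) follows for large $C_0$.

**Return to the scalar equation.** For $\phi\in L^2$, put $\Phi\phi=(e^{it\Delta}\phi,\overline{e^{it\Delta}\phi})$. If $u\in S$ solves $u=\Phi\phi+B(u)$, then so does $(\overline{u^-},\overline{u^+})$. The uniqueness proof of Lemma 3 applies unchanged to pairs, so $u^-=\overline{u^+}$ and $u^+$ solves (1.1). Consequently
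$$u=\Phi\phi+B(u)\ \text{ and }\ \|u\|_S\le1\quad\Longrightarrow\quad\phi\in\mathcal G. \tag{4.4}$$

## 5. Proof of Theorem 1

The sequence $\|f_k\|_{L^2}$ is only square summable, whereas Theorem 4 needs a power gain. Bundling distant frequencies provides it.

**Lemma 8.** *There is $\gamma\in(0,\frac16]$, depending only on $d$ and $p$, with the following property. For each $f\in L^2$, the set $\{k:f_k\ne0\}$ has a partition into finite sets $\Gamma_1,\Gamma_2,\dots$ such that, for all scalars $c_k$,*
$$\Big\|\sum_{k\in\Gamma_i}c_ke^{it\Delta}f_k\Big\|_{\mathcal Y}\lesssim\|f\|_{L^2}\,i^{-1/2-3\gamma}\Big(\frac1{|\Gamma_i|}\sum_{k\in\Gamma_i}|c_k|^3\Big)^{1/3}. \tag{5.1}$$

*Proof.* Since $\sum\|f_k\|_{L^2}^2\lesssim\|f\|_{L^2}^2$, we may normalize $\sum\|f_k\|_{L^2}^2=1$. For $n\ge0$, let
$$\mathcal A_n=\{k:2^{-n-1}<\|f_k\|_{L^2}\le2^{-n}\},\qquad D_n=2^{\lfloor n/d\rfloor},\qquad t_n=\lfloor D_n^\sigma\rfloor.$$
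Then $|\mathcal A_n|\le4^{n+1}$. Split $\mathcal A_n$ into residue classes modulo $D_n\mathbb Z^d$. Cut each class into sets of $t_n$ elements and at most one smaller set. Since $D_n^d\le2^n$ and $t_n\le2^n$, the number of sets is at most
$$4^{n+1}/t_n+D_n^d\lesssim4^n/t_n.$$

Let $\Gamma$ be one of these sets. Write $f_k=\sum_{|y|\le C}\square_{k+y}f_k$, and apply Lemma 7(3) to each translate $\Gamma+y$. This bounds the left side of (5.1) by
$$Cb_\Gamma\Big(\frac1{|\Gamma|}\sum_{k\in\Gamma}|c_k|^3\Big)^{1/3},\qquad b_\Gamma=2^{-n}t_n^{1/3}.$$
Take $a=2-\sigma/(6d)$. Since $t_n\gtrsim2^{n\sigma/d}$,
$$\sum_\Gamma b_\Gamma^a\lesssim\sum_n2^{n(2-a)}t_n^{-1/3}\lesssim1.$$
Order the sets by decreasing $b_\Gamma$. Then $b_{\Gamma_i}\lesssim i^{-1/a}$, and we define $\gamma$ by $1/a=\frac12+3\gamma$. ∎

We now estimate $\mathbb P(f^\omega\notin\mathcal G)$. Since $\mathcal G$ is closed, this probability is well defined and depends only on the law of $(g_k)$. We may assume that $\eta$ is positive and small.

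**Relabelling.** Set $N_0=\lfloor\eta^{-1/(2A_*)}\rfloor$. Then $N_0\ge N_*$ and $n_0=N_0^{A_*}\le\eta^{-1/2}$. Shift the labels of the sets $\Gamma_i$ so that they start at $n_0+1$. This costs a factor of at most $n_0+1$ in (5.1). Hence
$$\Big\|\Phi\sum_{k\in\Gamma_i}c_kf_k\Big\|_Y\lesssim\eta^{1/2}i^{-1/2-3\gamma}\Big(\frac1{|\Gamma_i|}\sum_{k\in\Gamma_i}|c_k|^3\Big)^{1/3}. \tag{5.2}$$
If there are only finitely many sets, the remaining vectors below are taken to be zero.

**Reduction to finitely many values.** We use a form of Maurey's empirical method. For $k\in\Gamma_i$, take copies $g_{k,\nu}$ of $g_k$, for $1\le\nu\le i^4$. Let $J_i$ be uniform on $\{1,\dots,i^4\}$, and take all these variables independent. The family $(g_{k,J_i})$ has the same law as $(g_k)$, so we may assume $g_k=g_{k,J_i}$. Define
$$\tilde g_k=i^{-4}\sum_\nu g_{k,\nu},\qquad v_{i,\nu}=\Phi\sum_{k\in\Gamma_i}g_{k,\nu}f_k,\qquad\tilde v_i=i^{-4}\sum_\nu v_{i,\nu}=\Phi\sum_{k\in\Gamma_i}\tilde g_kf_k,$$
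and put $z_0=\sum_i\tilde v_i$.

Let $\ell\ge6/\gamma$. The scalar case of (A1) gives $\|\tilde g_k\|_{L^\ell}\lesssim\ell\mu_\ell i^{-2}$. By (5.2) and Minkowski's inequality,
$$\|v_{i,\nu}\|_{L^\ell(\Omega;Y)}\lesssim\mu_\ell\eta^{1/2}i^{-1/2-3\gamma},\qquad\sum_i\|\tilde v_i\|_{L^\ell(\Omega;Y)}\lesssim\ell\mu_\ell\eta^{1/2}.$$
In particular, the series for $z_0$ converges absolutely in $Y$ almost surely. By Markov's inequality and a union bound, (3.1) fails with probability at most
$$(C\ell\mu_\ell\eta^{1/2})^\ell\Big(1+\sum_{i\ge2}i^{4-\gamma\ell}\Big)\le2(C\ell\mu_\ell\eta^{1/2})^\ell.$$

**Conclusion.** Condition on values of the $g_{k,\nu}$ for which (3.1) holds, and apply Theorem 4. In its notation $z_j=\Phi\phi_j$, where
$$\phi_j=\sum_{i\le n_j}\sum_{k\in\Gamma_i}g_kf_k+\sum_{i>n_j}\sum_{k\in\Gamma_i}\tilde g_kf_k.$$
By (4.4), all the $\phi_j$ lie in $\mathcal G$, outside an event of conditional probability at most $e^{-N_0}$.

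The sum $\sum_k(|g_k|^2+|\tilde g_k|^2)\|f_k\|_{L^2}^2$ has finite expectation, and the Fourier supports of the $f_k$ have bounded overlap. So, almost surely, $\phi_j\in L^2$ and $\phi_j\to f^\omega$ in $L^2$. Since $\mathcal G$ is closed,
$$\mathbb P(f^\omega\notin\mathcal G)\le e^{-N_0}+2(C\ell\mu_\ell\eta^{1/2})^\ell\qquad\text{for every }\ell\ge6/\gamma.$$
A fixed large $\ell$ gives the bound $C_R\eta^R$. If $\mu_\ell\lesssim\sqrt\ell$, the choice $\ell=\eta^{-1/6}$ gives $C\exp(-\eta^{-c})$.

Statement 1 follows by taking $I=[-T,T]$ and letting $T\to0$. Statement 2 follows by taking $I=\mathbb R$. Uniqueness, scattering and persistence of regularity come from Lemma 3, since $f\in H^s$ implies $f^\omega\in H^s$ almost surely. ∎

## 6. Proof of Proposition 2

Let $\varphi\ne0$ have Fourier transform in $C_c^\infty$. Put $k_n=(2^n,0,\dots,0)$ and
$$f=\sum_{n\ge n_*}n\,e^{ik_n\cdot x}\varphi,$$
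with $n_*$ large. Then $f\in H^s$ for every $s<0$. Let $\Pi_n$ be the translate to $k_n$ of a fixed smooth Fourier cutoff, chosen to select the $n$-th summand.

Suppose $u$ is a solution on $[0,T]$. Then $e^{it\Delta}f^\omega=u-\mathcal DF(u)$, and Bernstein's inequality gives
$$\sup_n\|\Pi_ne^{it\Delta}f^\omega\|_{L^r([0,T]\times\mathbb R^d)}\lesssim\|u\|_{L^r}+T^{1/r}\|F(u)\|_{L^1L^2}<\infty.$$
By Galilean invariance, the $n$-th norm on the left equals $nX_n$, where the $X_n$ are identically distributed and not almost surely zero. They are independent, because they involve disjoint sets of the $g_k$. By the Borel–Cantelli lemma, $\sup_nnX_n=\infty$ almost surely. Applying this with $T=1,\frac12,\frac13,\dots$ proves the proposition. ∎
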